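\documentclass{amsart}

\title[An Easton theorem for pseudopowers]{An Easton theorem for pseudopowers below $\aleph_{\omega_1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\pcf}{pcf}
\DeclareMathOperator{\Col}{Col}

\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\PP}{\mathbb P}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hfill $\blacksquare$\par\medskip}

\begin{document}
\begin{abstract}
The \emph{pseudopower} $\pp(\mu)$ is Shelah's measure of the power of a singular cardinal $\mu$. Below $\aleph_{\omega_1}$ it obeys three simple laws. We prove that these are the only laws on any proper initial segment, as long as the values stay below $\aleph_{\omega_1}$. That is, if $\delta<\omega_1$ and $F$ is a function from the limit ordinals $\beta\leq\delta$ into $\omega_1$ which obeys the three laws, then in some forcing extension $\aleph_\omega$ is strong limit and $\pp(\aleph_\beta)=\aleph_{F(\beta)}$ for all these $\beta$. The intervals $(\mu,\pp(\mu)]$ may overlap in any pattern that the laws permit. We assume a $2$-huge cardinal. The same forcing shows that every countable compact Hausdorff space, well ordered so that its initial segments are open, can occur as a pcf space.
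\end{abstract}
\maketitle

\section{introduction}

The \emph{singular cardinals problem} asks for a complete list of the laws of exponentiation at singular cardinals, like the list Easton \cite{Easton} gave for regular cardinals; see \cite{GitikICM}. Shelah \cite{ShelahBook} recast the problem in terms of pseudopowers. For $\mu$ of countable cofinality, $\pp(\mu)$ is the supremum of the cardinals $\cf(\prod a/D)$, where $a$ is a countable set of regular cardinals cofinal in $\mu$, and $D$ is an ultrafilter on $a$ containing no bounded set. For strong limit $\mu<\aleph_{\omega_1}$ we have $\pp(\mu)=2^\mu$. Unlike $2^\mu$, the pseudopower still carries information about $\mu$ when the power of a smaller cardinal exceeds $\mu$.

Following work of Magidor \cite{Magidor}, Shelah \cite{Shelah83} and Gitik and Magidor \cite{SCHrevisited} showed that $\pp(\aleph_\omega)$ can be any successor cardinal between $\aleph_\omega$ and $\aleph_{\omega_1}$. Merimovich \cite{MerimovichGap} and Jirattikansakul \cite{Jir} produced finite gaps at many small singular cardinals simultaneously. The latter did so by adding collapses to Gitik's forcing with overlapping extenders \cite{Gitikblow}.

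A new difficulty appears when $\mu<\mu'<\pp(\mu)$ and $\pp(\mu')$ is also to be large. The forcing at $\mu$ must then come \emph{after} the forcing at $\mu'$, so infinitely many such cardinals call for an ill-founded iteration; see Shelah's discussion in \cite[\S1]{Shelah666}. Gitik and Shelah \cite{GitikShelah} handled finitely many overlapping cardinals. Gitik handled countably many, and later uncountably many \cite{GitikShort,GitikSWH}, which refuted Shelah's Weak Hypothesis. The singular cardinals in those models are large. We know of no earlier model with infinitely many overlapping cardinals below $\aleph_{\omega_1}$.

Let $\delta$ be a countable limit ordinal. A function $F$ from the limit ordinals $\beta\leq\delta$ into $\omega_1$ is \emph{admissible} if, with $\alpha$ and $\beta$ ranging over its domain:
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $F(\beta)$ is a successor ordinal greater than $\beta$.
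\item\label{F2} If $\alpha<\beta<F(\alpha)$, then $F(\beta)\leq F(\alpha)$.
\item\label{F3} For each $\beta$ there is an ordinal $\alpha_0<\beta$ such that $F(\alpha)\leq F(\beta)$ whenever $\alpha_0<\alpha<\beta$.
\end{enumerate}
By Shelah's pcf theory, if $\pp(\aleph_\beta)=\aleph_{F(\beta)}<\aleph_{\omega_1}$ for all limit $\beta\leq\delta$, then $F$ is admissible (Lemma \ref{laws}). Our main result is the converse.

\begin{thm}\label{main}
Assume there is a $2$-huge cardinal. Let $\delta$ be a countable limit ordinal and let $F$ be admissible. Then there is a forcing extension with no new reals in which $\aleph_\omega$ is strong limit and $\pp(\aleph_\beta)=\aleph_{F(\beta)}$ for every limit ordinal $\beta\leq\delta$.
\end{thm}

Shelah \cite[\S1]{Shelah666} also asks for all the rules of the pcf calculus, and for the possible isomorphism types of the sequence of ideals $\langle J_{<\theta}[a]:\theta\in\pcf(a)\rangle$. If $a$ is a set of uncountable regular cardinals and $\pcf(a)$ is countable, then $\pcf$ is the closure operator of a compact Hausdorff topology on $\pcf(a)$ in which all initial segments are open. We show that nothing more can be proved about this ordered space. This answers the second question whenever $\pcf(a)$ is countable.

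\begin{thm}\label{universal}
Assume there is a $2$-huge cardinal, and let $\eta<\omega_1$. There is a forcing extension with no new reals in which $\aleph_\omega$ is strong limit and the following holds. For every compact Hausdorff topology on $\eta+1$ in which all initial segments are open, there is an increasing map $x\mapsto\chi_x$ from $\eta+1$ into $\pcf\{\aleph_n:0<n<\omega\}$ such that
\[
\pcf\{\chi_x:x\in Y\}=\{\chi_x:x\in\overline Y\}\quad\text{for every }Y\subseteq\eta+1 .
\]
\end{thm}

Here are some comments on the scope of these results. Constant functions with a successor value above $\delta$ are admissible. So, for example, all singular cardinals up to $\aleph_{\omega^2}$, or up to any given $\aleph_\delta$, can have the same pseudopower. We do not decide whether $\pp(\aleph_\beta)<\aleph_{\omega_1}$ for all countable limit $\beta$, which is the central open problem of the subject. Theorem \ref{main} shows that if this bound is provable, then together with \ref{F1}--\ref{F3} it is a complete list of laws for $\pp$ on each proper initial segment of $\aleph_{\omega_1}$. We prove nothing about $\aleph_{\omega_1}$ itself. The large cardinal hypothesis was chosen to keep the proof short, and is presumably far from optimal.

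The construction borrows several ideas. At each singular cardinal we use a form of the diagonal extender-based forcing of Gitik and Magidor \cite{EBF}, with the extenders presented through objects as in Merimovich \cite{Merimovichpri}. The collapses act on the reflected generators, as in \cite{Gitikcol} and \cite{Jir}. Each level spares only finitely many reflected cardinals, as in \cite{Shelah83} and \cite{SCHrevisited}. What is new is the way these forcings are combined. We list all their levels in one $\omega$-sequence, and let the generators used at a level depend only on the earlier levels with \emph{larger} critical point. The collapsing conditions are ground model objects, and each is reflected along a prescribed finite route.

We write $q\leq p$ when $q$ is the stronger condition, and $\Col(\chi,{<}\chi')$ for the L\'evy collapse. Limit ordinals are nonzero. The paper is arranged as follows:
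\begin{itemize}
\item Section \ref{prelim} derives the three laws, fixes the large cardinals, and sets up the bookkeeping for the collapses.
\item Section \ref{forcing} defines the forcing and gives its basic properties.
\item Section \ref{prikry} proves an integration lemma and the strong Prikry property.
\item Section \ref{cardinalpreserve} determines the cardinals of the extension.
\item Section \ref{scaleanalysis} constructs scales, bounds their lengths, and proves the two theorems.
\end{itemize}

\section{preliminaries}\label{prelim}

We use the following facts about a countable set $a$ of uncountable regular cardinals; see \cite{AM} or \cite{ShelahBook}. The set $\pcf(a)$ has a largest element. An ultrafilter $D$ on $a$ has $\cf(\prod a/D)<\lambda$ iff it meets the ideal $J_{<\lambda}[a]=\{a'\subseteq a:\pcf(a')\subseteq\lambda\}$. If $a'\subseteq\pcf(a)$ is countable, then $\pcf(a')\subseteq\pcf(a)$. If $a$ is an interval of regular cardinals, so is $\pcf(a)$.

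\begin{lemma}[Shelah]\label{laws}
If $\pp(\aleph_\beta)=\aleph_{F(\beta)}<\aleph_{\omega_1}$ for all limit $\beta\leq\delta$, then $F$ is admissible.
\end{lemma}

\begin{proof}
Let $a_{\alpha,\beta}=\{\aleph_{\xi+1}:\alpha\leq\xi<\beta\}$ and $m(\alpha,\beta)=\max\pcf(a_{\alpha,\beta})$. As $\alpha$ increases to $\beta$, $m(\alpha,\beta)$ is nonincreasing, so it has a constant value $m$ from some $\alpha_0$ on. No tail of $a_{0,\beta}$ is in $J_{<m}$, so some ultrafilter avoids both $J_{<m}$ and the bounded sets. Hence $\pp(\aleph_\beta)=m$. This is regular, which gives \ref{F1}. For limit $\alpha\in(\alpha_0,\beta)$ we have $\pp(\aleph_\alpha)\leq m(\alpha_0,\alpha)\leq m$, which gives \ref{F3}. If $\alpha<\beta<F(\alpha)$, then $a_{\alpha,\beta}\subseteq\pcf(a_{\alpha',\alpha})$ for all $\alpha'<\alpha$. So $m\leq m(\alpha,\beta)\leq m(\alpha',\alpha)$, which gives \ref{F2}.
\end{proof}

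Write $\kappa\to\lambda$ if there is an elementary $j:V\to M$ with critical point $\kappa$, $j(\kappa)=\lambda$ and ${}^\lambda M\subseteq M$. Suppose $j:V\to M$ witnesses that $\kappa$ is $2$-huge, and let $U$ be the derived normal measure. Then $\kappa\to j(\kappa)$ holds in $M$, so $X=\{\alpha<\kappa:\alpha\to\kappa\}\in U$. For $\alpha\in X$ the relation $\alpha\to\kappa$ holds in $M$, so $\{\beta<\kappa:\alpha\to\beta\}\in U$. A diagonal intersection gives an uncountable set $I^*$ such that $\alpha\to\beta$ for all $\alpha<\beta$ in $I^*$. This set is all we need.

Fix an admissible $F$. Setting $F(\beta)=\beta+1$ at further limit ordinals preserves admissibility. So, after increasing $\delta$, we may assume that all values of $F$ are below $\delta+\omega$.

Choose an increasing continuous sequence $\langle\theta_\xi:\xi<\delta+\omega\rangle$ such that $\theta_0=\omega$, $\theta_{\beta+1}=\theta_\beta^+$ when $\beta$ is zero or limit, and all the other terms with successor index lie in $I^*$. Let $I$ be the set of these other terms. The cardinal $\theta_2$ is $\lambda$-supercompact for all $\lambda\in I$. So $2^{\theta_\beta}=\theta_\beta^+$ for limit $\beta$, by Solovay's theorem \cite{Solovay}. Hence $\Lambda^{<\Lambda}=\Lambda$ whenever $\Lambda=\theta_{F(\beta)}$.

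Let $\beta$ be zero or limit. By \ref{F2}, $F$ is nonincreasing on the set of $\alpha$ with $\beta<F(\alpha)<\beta+\omega$, so it has only finitely many values in $(\beta,\beta+\omega)$. Call $\beta+k$ \emph{available} if $k\geq3$ is odd and $\beta+k$ exceeds all these values.

Enumerate $\delta+\omega$ as $\langle\zeta_n:n<\omega\rangle$. Let $b$ map $\omega$ onto the limit ordinals $\leq\delta$, taking each value infinitely often. We call the natural numbers \emph{levels} and the sets $b^{-1}\{\beta\}$ \emph{blocks}. The next level after $n$ in its block is denoted by $n^*$. By recursion, choose an available $\xi_n<b(n)$ which exceeds all those $\xi_m$ and $\zeta_m$, for $m<n$, that are below $b(n)$. Put
\[
\kappa_n=\theta_{\xi_n},\qquad \kappa_n^-=\theta_{\xi_n-1},\qquad \mu_n=\theta_{b(n)},\qquad \Lambda_n=\theta_{F(b(n))}.
\]
If $\Lambda_n\in I$, let $\lambda_n=\Lambda_n$. Otherwise $\Lambda_n=\theta_\beta^+$ for a limit $\beta\geq b(n)$. In that case choose $\lambda_n\in I\cap(\kappa_n,\theta_\beta)$ with unavailable index, increasing to $\theta_\beta$ along the block. Let $K=\{\kappa_n:n<\omega\}$. None of $\kappa_n^-$, $\lambda_n$, $\Lambda_n$ is in $K$. The choice of the $\xi_n$ gives:
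\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} If $m<n$ and $\kappa_m>\kappa_n$, then $\kappa_m>\mu_n$.
\item\label{N2} If $m<n$, then either $b(n)\leq\zeta_m$ or $\zeta_m<\xi_n$.
\end{enumerate}
In particular, along the block $b^{-1}\{\beta\}$ the $\kappa_n$ increase to $\theta_\beta$.

An \emph{$n$-object} is an isomorphism $\pi$ from an elementary submodel of $V_{\lambda_n}$ onto $V_{\kappa_n}$. By convention $\pi(\lambda_n)=\kappa_n$. Let $\Omega_n$ be the set of $n$-objects. Fix $j_n$ witnessing $\kappa_n\to\lambda_n$, and put
\[
U_n=\{A\subseteq\Omega_n:(j_n\restriction V_{\lambda_n})^{-1}\in j_n(A)\}.
\]
This is a $\kappa_n$-complete ultrafilter, and it has the following properties.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} If $x\in V_{\lambda_n}$, then $x\in\dom(\pi)$ for almost all $\pi$. If $x\in V_{\kappa_n}$, then $\pi(x)=x$ for almost all $\pi$.
\item\label{O2} For each $\phi:\Omega_n\to V_{\kappa_n}$ there is a unique $x\in V_{\lambda_n}$ with $\phi(\pi)=\pi(x)$ for almost all $\pi$, namely $x=j_n(\phi)((j_n\restriction V_{\lambda_n})^{-1})$.
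\end{enumerate}

For finite $s\subseteq\omega$ let $\Omega_s=\prod_{n\in s}\Omega_n$. ``Almost everywhere'' (a.e.) refers to the product of the $U_n$, with the least level quantified outermost. This ultrafilter is $\min_{n\in s}\kappa_n$-complete. We freely add dummy coordinates to functions and statements, which does not affect what holds a.e.

\begin{defn}
Every function on $\Omega_\emptyset$ is \emph{short}, and we identify it with its value. If $m=\min(s)$, a function $\phi$ on $\Omega_s$ is \emph{short} if there are at most $\kappa_m$ distinct sections $\phi(\pi,\cdot)$ for $\pi\in\Omega_m$, and all of them are short.
\end{defn}

The following facts are immediate by induction on $|s|$. Shortness is preserved by adding dummy coordinates, by composing on the left with any function, and by forming tuples of length less than $\min_{n\in s}\kappa_n$. If $\phi$ is short on $\Omega_s$ and $s_0$ is an initial segment of $s$, then $\vec\pi\mapsto\phi(\vec\pi,\cdot)$ is short on $\Omega_{s_0}$. If $n>\max(s)$, then $\pi_n(\phi(\vec\pi))$ is short on $\Omega_{s\cup\{n\}}$. Here and below, undefined values of such functions are read as $0$.

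\begin{lemma}\label{short}
Let $\phi$ be short on $\Omega_s$.
\begin{enumerate}
\item\label{S1} If $\chi$ is regular, $\chi\neq\kappa_n$ for all $n\in s$, and $\phi<\chi$ a.e., then $\phi<\xi$ a.e.\ for some $\xi<\chi$.
\item\label{S2} For each infinite cardinal $\rho$ there is a short function $\Phi$ of the coordinates $n$ with $\kappa_n>\rho$, with values in $[\ran(\phi)]^{\leq\rho}$, such that $\phi\in\Phi$ everywhere.
\item\label{S3} Suppose $\ran(\phi)\subseteq V_\Lambda$, and each $n\in s$ has $\lambda_n\leq\Lambda$ or $\kappa_n>\Lambda$. Then $\phi$ agrees a.e.\ with a short function, into $\ran(\phi)$, of the coordinates with $\lambda_n\leq\Lambda$.
\item\label{S4} There are $e_n:\prod_{m\in s\cap n}\kappa_m\to\lambda_n$ for $n\in s$, and $\Psi:\prod_{n\in s}\kappa_n\to\ran(\phi)$, such that $\phi(\vec\pi)=\Psi(\vec\nu)$ a.e., where $\nu_n=\pi_n(e_n(\vec\nu\restriction n))$.
\end{enumerate}
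\end{lemma}

\begin{proof}
In each part we induct on $|s|$. Let $m=\min(s)$, and apply the induction hypothesis once to each of the at most $\kappa_m$ sections.

(\ref{S1}) Almost every section has a bound. If $\kappa_m<\chi$, take the supremum of the bounds. If $\kappa_m>\chi$, the bound is constant a.e.

(\ref{S2}) If $\kappa_m>\rho$, use the functions obtained as the sections of $\Phi$. Otherwise let $\Phi$ be their pointwise union.

(\ref{S3}) If $\lambda_m\leq\Lambda$, use the functions obtained as sections. Otherwise they lie in $V_{\Lambda+\omega}$, which has size less than $\kappa_m$, so one of them occurs a.e.

(\ref{S4}) List the sections as $\langle\phi_\nu:\nu<\kappa_m\rangle$. By \ref{O2} there is $e_m<\lambda_m$ with $\phi(\pi,\cdot)=\phi_{\pi(e_m)}$ a.e. When $\nu_m=\nu$, let $\Psi$ and the remaining $e_n$ be those for $\phi_\nu$.
\end{proof}

We turn to the collapses. A \emph{slot} will be a triple $t=(\sigma,\sigma',s)$, where $s$ is a finite set of levels called the \emph{route} of $t$. The slot starts out holding a condition in $\Col(\sigma,{<}\sigma')$, and this condition is reflected at each level of the route.

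Let $\rho^\#=\rho^+$ for $\rho\in K$, and $\rho^\#=\rho$ otherwise. The \emph{fixed} slots are the triples $(\theta_\xi^\#,\theta_{\xi+1},\emptyset)$ with $\theta_{\xi+1}\in I\setminus K$. The other slots form finite sets $J_n$, defined by recursion on $n$. Let $P_n$ consist of those members of $I\cap[\kappa_n^-,\lambda_n]$ which occur among $\lambda_n$, the cardinals $\kappa_m^-$ and $\kappa_m$ for $m\leq n$, and the $\theta_{\zeta_m}$ for $m<n$. For consecutive $\rho<\rho'$ in $P_n$:
\begin{itemize}
\item If $\rho'=\kappa_m$ with $m<n$, so that $\rho=\kappa_m^-$, put $(\sigma,\sigma',s\cup\{n\})$ into $J_n$ for every $(\sigma,\sigma',s)\in J_m$.
\item Otherwise put $(\rho^\#,\rho',\{n\})$ into $J_n$.
\end{itemize}
There are countably many slots. Consecutive levels $m<n$ of a route satisfy $\kappa_n<\kappa_m^-<\kappa_m<\lambda_n$.

\begin{defn}
A \emph{frame} $H$ assigns to each slot $t$ a pair of cardinals $H(t)$, which we call an interval. The frame of length $0$ is given by $H(\sigma,\sigma',s)=(\sigma,\sigma')$. Let $H$ have length $\ell$, and let $\pi\in\Omega_\ell$ fix $\kappa_\ell^-$. Then $H+\pi$ is obtained by applying $\pi$ to both ends of $H(t)$ for every $t$ with $\ell$ on its route, provided all these values are defined. The frames of length $\ell+1$ are those of the form $H+\pi$.
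\end{defn}

Intervals $(\chi_i,\chi_i')$, $i\leq k$, are said to \emph{tile} $[\chi_0,\chi_k']$ if $\chi_i<\chi_i'$, each $\chi_i'$ is inaccessible, and $\chi_{i+1}$ is $\chi_i'$ or its cardinal successor.

\begin{lemma}\label{frames}
Let $H$ be a frame of length $\ell$, and let $t$ be a slot.
\begin{enumerate}
\item\label{H1} For $m<\ell$, the intervals $H(t')$ with $t'\in J_m$ tile $[\kappa_m^-,\kappa_m]$.
\item\label{H2} If $m$ is the last level below $\ell$ on the route of $t$, then $H(t)$ is one of the tiles of $[\kappa_m^-,\kappa_m]$. If $n$ is the first level $\geq\ell$ on the route of $t$, then $H(t)$ lies within $[\kappa_n^-,\lambda_n]$.
\item\label{H3} If $\ell$ is not on the route of $t$, then $H(t)$ starts at or above $\kappa_\ell^+$, or ends at or below $\kappa_\ell^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{H1}) By induction, in a frame of length $m$ the intervals of $J_m$ tile $[\kappa_m^-,\lambda_m]$. The next object is elementary, fixes $\kappa_m^-$, and sends $\lambda_m$ to $\kappa_m$. Later steps do not move these slots.

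(\ref{H2}) Cutting the route of $t$ after $m$ gives a slot of $J_m$ with the same interval. The second statement now follows from the inequalities for consecutive levels of a route, or from the definition of $J_n$ if the route starts at $n$.

(\ref{H3}) This is clear for fixed slots and for tiles. So suppose the route of $t$ starts at $n>\ell$. If $\kappa_\ell\notin[\kappa_n^-,\lambda_n]$, apply (\ref{H2}). Otherwise $\kappa_\ell^-$ and $\kappa_\ell$ are consecutive in $P_n$, and $t$ comes from a different consecutive pair.
\end{proof}

\section{The forcing}\label{forcing}

A condition will consist of a scheme and a tree of objects. The scheme specifies the collapses, and says at which level each generator starts to produce Prikry points. Let
\[
S_n=\prod\{\kappa_m:m<n,\ b(m)=b(n)\},\qquad u(\ell,n)=\{m\in[\ell,n):\kappa_m>\kappa_n\}.
\]
By \ref{N1}, the ultrafilter on $\Omega_{u(\ell,n)}$ is $\mu_n^+$-complete.

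\begin{defn}
A \emph{scheme} of length $\ell$ is a triple $\fp=\langle H,c,g\rangle$ such that:
\begin{enumerate}
\item $H$ is a frame of length $\ell$, and $c(t)\in\Col(\chi,{<}\chi')$ for each slot $t$, where $(\chi,\chi')=H(t)$.
\item $g=\langle g_n:n\geq\ell\rangle$, and $g_n$ is a short function from $\Omega_{u(\ell,n)}$ to the power set of $(\Lambda_n\times\lambda_n)\times S_n$.
\item Almost everywhere, $g_n(\vec\pi)$ is a partial function from $\Lambda_n\times\lambda_n$ to $S_n$ of size less than $\kappa_n$.
\item If $n\neq n'$ are in the same block, then $g_n(\vec\pi)$ and $g_{n'}(\vec\pi)$ have disjoint domains a.e.
\end{enumerate}
We write $\fq\leq\fp$ if they have the same length and frame, $c^{\fq}(t)\supseteq c^{\fp}(t)$ for each $t$, and $g^{\fq}_n\supseteq g^{\fp}_n$ a.e.\ for each $n$.
\end{defn}

In a pair $(\epsilon,\gamma)\in\Lambda_n\times\lambda_n$, the ordinal $\gamma$ is the generator. We call $\epsilon$ the \emph{tag}; its purpose is to let us use $\gamma$ more than once. Since $u(\ell,\ell)=\emptyset$, $g_\ell$ is simply a partial function.

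\begin{defn}\label{onestep}
Let $\fp=\langle H,c,g\rangle$ have length $\ell$ and let $\pi\in\Omega_\ell$. The \emph{one-step extension} $\fp+\pi$ is $\langle H+\pi,c',g'\rangle$, where:
\begin{enumerate}
\item $c'(t)=\pi(c(t))$ if $\ell$ is on the route of $t$, and $c'(t)=c(t)$ otherwise.
\item $g'_n=g_n(\pi,\cdot)$ if $n>\ell$ and $\kappa_n<\kappa_\ell$.
\item $g'_{\ell^*}(\vec\pi)=g_{\ell^*}(\vec\pi)\cup\{((\epsilon,\gamma),\,g_\ell(\epsilon,\gamma)^\frown\pi(\gamma)):(\epsilon,\gamma)\in\dom(g_\ell)\}$.
\item $g'_n=g_n$ for the remaining $n>\ell$.
\end{enumerate}
We call $\pi$ \emph{addable} to $\fp$ if all of this is defined and the result is a scheme. The \emph{trace} of $\pi$ on $\fp$ is the list of the values of $\pi$ and the sections $g_n(\pi,\cdot)$ that are used here. For a sequence of objects, $\fp+\vec\pi$ is defined by iteration.
\end{defn}

Almost every $\pi$ is addable, by \ref{O1} and the definition of the product ultrafilters. Likewise, if $\fq\leq\fp$, then $\fq+\pi\leq\fp+\pi$ a.e. There are at most $\kappa_\ell^{<\kappa_\ell}=\kappa_\ell$ traces, and the trace determines $\fp+\pi$. Hence $\vec\pi\mapsto\fp+\vec\pi$ is short on each $\Omega_{[\ell,k)}$.

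\begin{lemma}\label{closure}
Let $\chi$ be regular and uncountable. Consider a decreasing sequence of fewer than $\chi$ schemes, which differ only at slots whose interval starts at or above $\chi$ and at levels $n$ with $\kappa_n\geq\chi$. Then the componentwise union is a lower bound. In particular, the order on schemes is $\sigma$-closed.
\end{lemma}

\begin{proof}
The collapses concerned are $\chi$-closed. Suppose $\kappa_n\geq\chi$. Then the functions $g_{n'}$, for $n'$ in the block of $n$, depend only on coordinates $m$ with $\kappa_m>\mu_n>\chi$. So their pointwise unions are short, and the fewer than $\chi$ requirements concerning any two levels of the block hold simultaneously a.e.
\end{proof}

A \emph{tree} from $\ell$ is a nonempty set $T\subseteq\bigcup_{k\geq\ell}\Omega_{[\ell,k)}$, closed under initial segments, in which the immediate successors of each node form a set of measure one. We write $T(k)=T\cap\Omega_{[\ell,k)}$. Countably many statements that hold a.e.\ can be made to hold throughout a subtree.

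\begin{defn}
A \emph{condition} in $\PP$ is a pair $p=(\fp,T^p)$, where $\fp$ is a scheme of some length $\ell$, $T^p$ is a tree from $\ell$, and each $\vec\pi\in T^p$ can be added to $\fp$ step by step. For $\vec\pi\in T^p$, the condition $p+\vec\pi$ consists of $\fp+\vec\pi$ and the part of $T^p$ above $\vec\pi$.

We call $q$ a \emph{direct extension} of $p$, and write $q\leq^*p$, if $T^q\subseteq T^p$ and $\fq+\vec\pi\leq\fp+\vec\pi$ for all $\vec\pi\in T^q$. We write $q\leq p$ if $q\leq^*p+\vec\pi$ for some $\vec\pi\in T^p$.
\end{defn}

If $q\leq^*p$ and $\vec\pi\in T^q$, then $q+\vec\pi\leq^*p+\vec\pi$. So $\leq$ is transitive, and $\{p+\vec\pi:\vec\pi\in T^p(k)\}$ is predense below $p$ for each $k\geq\ell$. We often use the following observation. If $\fq$ extends the schemes of countably many conditions, then some $(\fq,T)$ is a direct extension of all of them. In particular, $\leq^*$ is $\sigma$-closed.

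Let $G$ be generic. Once the length exceeds every level on the route of a slot $t$, its interval no longer changes. We call this the \emph{final interval} of $t$. By density, $G$ adds a generic filter for the corresponding L\'evy collapse.

Define partial functions $f_n$ by setting $f_n(x)=g^{\fp}_{k}(x)(n)$ whenever $p\in G$ has length $k>n$, $k$ is in the block of $n$, and $x\in\dom(g^{\fp}_k)$. Any two such conditions have a common extension whose length is in the same block, and the sequence it attaches to $x$ end-extends both. So $f_n$ is well defined. If $p$ has length $n$ and $(\epsilon,\gamma)\in\dom(g_n^{\fp})$, then
\begin{equation}\label{value}
p+\pi\Vdash\dot f_n(\epsilon,\gamma)=\pi(\gamma).
\end{equation}

The objects themselves are forgotten by the forcing. The next lemma lets us record any one of their values.

\begin{lemma}\label{record}
Let $p$ have length $\ell\leq n$, and let $e:\Omega_{[\ell,n)}\to\lambda_n$ be short. There are $q\leq^*p$ and $\epsilon<\Lambda_n$ such that for all $\vec\pi\in T^q(n+1)$,
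\[
q+\vec\pi\Vdash\dot f_n(\epsilon,e(\vec\pi))=\pi_n(e(\vec\pi)).
\]
\end{lemma}

\begin{proof}
For each $n'\geq\ell$ in the block of $n$, the supremum of the tags in $g_{n'}(\vec\pi)$ is a short function, and it is below $\Lambda_n$ a.e. Since $\Lambda_n$ is regular and not in $K$, Lemma \ref{short}(\ref{S1}) gives one $\epsilon<\Lambda_n$ which exceeds each of these functions a.e. Lemma \ref{short}(\ref{S2}) gives a short $X:\Omega_{u(\ell,n)}\to[\lambda_n]^{\leq\kappa_n^-}$ with $e\in X$. Form $\fq$ by adding $\{\epsilon\}\times X(\vec\pi)$ to the domain of $g_n(\vec\pi)$, with the zero sequence as value. Choose a tree so that $q\leq^*p$, and apply (\ref{value}).
\end{proof}

\section{prikry property}\label{prikry}

\begin{lemma}[The integration lemma]\label{integrate}
Let $D$ be a dense open set in the order on schemes, and let $\fp$ have length $\ell$. There is $\fq\leq\fp$ such that for every $k\geq\ell$, $\fq+\vec\pi\in D$ for almost all $\vec\pi\in\Omega_{[\ell,k)}$.
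\end{lemma}

\begin{proof}
Let $D'$ be the set of schemes $\fq$ such that $\fq+\pi\in D$ a.e. It is open. We show that it is dense. Then $D,D',D'',\dots$ are all dense open, and the lemma follows by $\sigma$-closure.

Put $\kappa=\kappa_\ell$. The \emph{upper part} of a scheme with the frame of $\fp$ consists of the $g_n$ with $\kappa_n>\kappa$, and the $c(t)$ such that $\ell$ is not on the route of $t$ and $H(t)$ starts above $\kappa$. We use the same name for these components after one step. Changing the upper part affects neither addability nor traces. By \ref{N1}, if $n>\ell$ and $\kappa_n<\kappa$, then the whole block of $n$ lies below $\kappa$.

Choose addable objects $\pi_i$, for $i<\kappa$, which represent all the traces of addable objects. For addable $\pi$, let $i(\pi)$ be the least index with the same trace as $\pi$. We build a decreasing sequence $\langle\fp_i:i\leq\kappa\rangle$ with $\fp_0=\fp$, changing only the upper part. At limit stages use Lemma \ref{closure} with $\chi=\kappa^+$. Given $\fp_i$, choose $\fr_i\leq\fp_i+\pi_i$ in $D$. Let $\fp_{i+1}$ have the upper part of $\fr_i$, except that we delete from $g_{\ell^*}$ the pairs whose argument lies in $\dom(g_\ell)$.

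Since $\dom(g_\ell)\subseteq\dom(g^{\fr_i}_{\ell^*})$ a.e., the domains in the block of $\ell$ remain a.e.\ disjoint. So $\fp_{i+1}$ is a scheme below $\fp_i$. If $i(\pi)=i$, adding $\pi$ restores the deleted pairs. Hence the upper part of $\fp_\kappa+\pi$ extends that of $\fr_{i(\pi)}$.

Let $\fq$ have the same $g_\ell$ and the same upper part as $\fp_\kappa$. By Lemma \ref{frames}(\ref{H3}), the remaining components are of three kinds.
\begin{itemize}
\item If $\kappa_n<\kappa$, let $g^{\fq}_n(\pi,\cdot)=g_n^{\fr_{i(\pi)}}$. This is allowed because $\ell=\min u(\ell,n)$, and the resulting function is short.
\item If $\ell$ is not on the route of $t$ and $H(t)$ ends at or below $\kappa_\ell^-$, then $c^{\fr_{i(\pi)}}(t)$ has fewer than $\kappa$ possible values. Let $c^{\fq}(t)$ be the value taken a.e.
\item If $\ell$ is on the route of $t$, then $c^{\fr_{i(\pi)}}(t)\in V_\kappa$. By \ref{O2}, choose $c^{\fq}(t)$ with $\pi(c^{\fq}(t))=c^{\fr_{i(\pi)}}(t)$ a.e. By elementarity, it belongs to the collapse given by $H(t)$ and extends $c^{\fp}(t)$.
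\end{itemize}
Then $\fq$ is a scheme and $\fq\leq\fp$. There are only countably many slots, so $\fq+\pi\leq\fr_{i(\pi)}$ a.e. Thus $\fq\in D'$.
\end{proof}

Let $\dot\xi$ be a name for an ordinal. A scheme $\fr$ \emph{gives $\dot\xi$ the value} $\xi$ if some condition $(\fr,T)$ forces $\dot\xi=\xi$. A scheme gives at most one value, and every stronger scheme gives the same value.

\begin{thm}\label{strongprikry}
Let $p$ have length $\ell$, and let $\dot\xi$ be a name for an ordinal. There are $q\leq^*p$, $k\geq\ell$ and a short $\phi$ on $\Omega_{[\ell,k)}$ such that $q+\vec\pi\Vdash\dot\xi=\phi(\vec\pi)$ for all $\vec\pi\in T^q(k)$. Consequently $(\PP,\leq,\leq^*)$ has the Prikry property, and $\PP$ adds no reals.
\end{thm}

\begin{proof}
Let $D$ consist of the schemes which give $\dot\xi$ a value, together with those that have no extension which does. By Lemma \ref{integrate} there is $q\leq^*p$ with $\fq+\vec\pi\in D$ for all $\vec\pi\in T^q$. Shrink $T^q$ so that for each $k$, either all or none of the schemes $\fq+\vec\pi$ with $\vec\pi\in T^q(k)$ give a value.

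Some $r\leq q$ decides $\dot\xi$, say $r\leq^*q+\vec\pi$ with $\vec\pi\in T^q(k)$. Since $\fq+\vec\pi\in D$, it gives a value. So every $\vec\pi\in T^q(k)$ yields a value $\phi(\vec\pi)$. As a function of $\fq+\vec\pi$, $\phi$ is short. Above each $\vec\pi\in T^q(k)$, intersect $T^q$ with a tree that witnesses this value.

If $\dot\xi$ names a truth value, then $\phi$ is constant a.e. This gives the Prikry property. Together with the $\sigma$-closure of $\leq^*$, it shows that no reals are added.
\end{proof}

\section{cardinal preservation}\label{cardinalpreserve}

The part of $\PP$ below a cardinal $\chi$ is usually much larger than $\chi$. It also involves collapses above $\chi$, and it depends on the objects chosen above $\chi$. So $\PP$ does not factor at $\chi$. However, the schemes of any one length split into a $\chi$-closed part and a $\chi$-c.c.\ part, and this is enough.

\begin{lemma}\label{cof}
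Let $\chi$ be the right end of a final interval. Let $\chi'=\chi$, or let $\chi'=\theta_\beta^+>\chi$ for a limit $\beta$. Then $\cf(\chi')\geq\chi$ in $V[G]$.
\end{lemma}

\begin{proof}
Let $\tau<\chi$, and let $\dot h$ name a function from $\tau$ to $\chi'$. Let $p$ be a condition in which the given interval is already final. We find $q\leq p$ which forces that $\dot h$ is bounded.

Let $\theta_\zeta=\min(I\setminus\chi)$. Either $\chi=\theta_\zeta\notin K$, or $\theta_\zeta=\kappa_m$ for some $m$ below the length of $p$, and $\chi$ is the right end of a tile of $[\kappa_m^-,\kappa_m]$. Extend $p$ so that $\zeta\in\{\zeta_i:i<\ell\}$, where $\ell$ is the length of $p$. Let $H$ be its frame. By \ref{N2}, each level $n\geq\ell$ is either \emph{low}, meaning $\mu_n<\chi$, or \emph{high}, meaning $\kappa_n^-\geq\chi$. Levels in the same block are of the same kind. Fix an infinite cardinal $\bar\mu<\chi$ which bounds $\mu_n$ for all low $n$.

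Each interval $H(t)$ starts at or above $\chi$, or ends at or below $\chi$. This is clear for fixed slots and for tiles. Suppose the route of $t$ starts at $n\geq\ell$. Then $\theta_\zeta$ is in $P_n$ if it lies in $[\kappa_n^-,\lambda_n]$, and if $\theta_\zeta=\kappa_m$, then $H(t)$ does not end at $\kappa_m$. So the assertion holds for $t$ as well.

Fix $k\geq\ell$. Let $J^k$ be the set of slots $t$ such that $H(t)$ starts at or above $\chi$ and the route of $t$ has no low level in $[\ell,k)$. Consider a scheme of length at most $k$ whose frame is obtained from $H$ by adding objects. Its \emph{top} consists of its intervals and collapses at the slots in $J^k$, and its $g_n$ for high $n$. The rest is its \emph{bottom}. Lemma \ref{frames}(\ref{H2}) and Definition \ref{onestep} give the following.
\begin{enumerate}[label=(\alph*)]
\item\label{Ta} The intervals in the top start at or above $\chi$. So the order on tops is $\chi$-closed, by Lemma \ref{closure}.
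\item\label{Tb} At length $k$, each interval in the bottom ends at or below $\chi$. It is either the same as in $H$, or lies below $\bar\mu$.
\item\label{Tc} The top of one scheme and the bottom of another with the same frame form a scheme.
\item\label{Td} A step at a low level leaves the top unchanged. A step at a high level computes the new top from the old top and the object. So if $\fq$ has frame $H$ and $\vec\pi\in\Omega_{[\ell,k)}$, the top of $\fq+\vec\pi$ is given by a short function $z^k_{\fq}(\vec\pi)$ of the high coordinates alone.
\end{enumerate}
For $i<\tau$ and a top $z$ of length $k$, let $X_i(z)$ be the set of values given to $\dot h(i)$ by the schemes of length $k$ whose top extends $z$.

\begin{claim}
Every top of length $k$ has an extension $z$ with $|X_i(z)|<\chi$.
\end{claim}

\begin{claimproof}
Suppose not. By \ref{Ta} there are schemes $\fr_\alpha$ of length $k$, for $\alpha<\chi$, which have decreasing tops and give distinct values to $\dot h(i)$. Recall that $\chi$ is inaccessible in $V$. By \ref{Tb} we may assume that all $\fr_\alpha$ have the same frame.

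We code the bottom of $\fr_\alpha$ by a single partial function $B_\alpha$. Let $n\geq k$ be low. By $\mu_n^+$-completeness there are $\nu<\kappa_n$, functions $x_{n,j}$ on $\Omega_{u(k,n)}$, and constants $v_{n,j}\in S_n$ such that
\[
g_n^{\fr_\alpha}(\vec\pi)=\{(x_{n,j}(\vec\pi),v_{n,j}):j<\nu\}\quad\text{a.e.}
\]
Write $[x]$ for the class of $x$ under a.e.\ equality, among the functions into $\Lambda_n\times\Lambda_n$ of finitely many coordinates. Put $B_\alpha(b(n),[x_{n,j}])=(n,v_{n,j})$. This is a function, by the definition of a scheme. Add to $B_\alpha$ the disjoint union of the collapsing conditions in the bottom.

The $B_\alpha$ have size at most some fixed cardinal below $\chi$, and each argument has fewer than $\chi$ possible values. By the $\Delta$-system lemma there are $\alpha<\alpha'$ such that $B_\alpha\cup B_{\alpha'}$ is a function. Inequivalent functions differ a.e. So, by $\mu_n^+$-completeness again, the componentwise union of the two bottoms satisfies the requirements for a scheme. Together with the top of $\fr_{\alpha'}$, it forms a scheme below both $\fr_\alpha$ and $\fr_{\alpha'}$. This is impossible, as they give different values.
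\end{claimproof}

Let $\fq\leq\fp$. By the claim and \ref{Tc}, the requirement that $|X_i(z)|<\chi$ for the top $z$ is dense and open among the schemes of length $k$ under consideration. Lemma \ref{integrate} gives $\fq'\leq\fq$ with $|X_i(z^k_{\fq'}(\vec\pi))|<\chi$ a.e. This property depends only on the top of $\fq'$, so we may give $\fq'$ the bottom of $\fq$. The cardinal $\chi'$ is regular in $V$ and is not $\kappa_n$ for any $n\geq\ell$. So Lemma \ref{short}(\ref{S1}) gives $\xi_{i,k}<\chi'$ with
\[
X_i(z^k_{\fq'}(\vec\pi))\subseteq\xi_{i,k}\quad\text{a.e.}
\]
This inclusion persists when $\fq'$ is strengthened.

Do this successively for all $i<\tau$ and $k\geq\ell$. We change only high levels and slots that start at or above $\chi$, so Lemma \ref{closure} provides lower bounds. Let $\fq$ be the final scheme, and let $\xi=\sup_{i,k}\xi_{i,k}<\chi'$. The product ultrafilter on the high coordinates is $\chi$-complete. So for each $k$, almost every $\vec\pi$ satisfies $X_i(z^k_{\fq}(\vec\pi))\subseteq\xi$ for all $i<\tau$ at once. Choose $q=(\fq,T)\leq^*p$ such that this holds throughout $T$.

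Suppose $r\leq q$ decides $\dot h(i)$. Then $r\leq^*q+\vec\pi$ for some $k$ and $\vec\pi\in T(k)$, and the value lies in $X_i(z^k_{\fq}(\vec\pi))$. Hence $q\Vdash\ran(\dot h)\subseteq\xi$.
\end{proof}

\begin{lemma}\label{cardinals}
In $V[G]$, the right end of every final interval is regular, and $\aleph_\omega$ is strong limit. For each limit $\beta\leq\delta$ we have $\theta_\beta=\aleph_\beta$ and $\theta_{F(\beta)}=\aleph_{F(\beta)}$.
\end{lemma}

\begin{proof}
The right ends are regular by Lemma \ref{cof}, and they include all members of $I$. If $\theta_\beta^+$ were collapsed for a limit $\beta$, its new cofinality would be below some $\chi\in I\cap\theta_\beta$, contrary to Lemma \ref{cof}. Also $\theta_1=\omega_1$ is preserved, as there are no new reals. So every $\theta_\xi$ remains a cardinal.

All cardinals strictly inside a final interval are collapsed. By Lemma \ref{frames}(\ref{H1}), only finitely many cardinals remain between $\theta_\xi$ and $\theta_{\xi+1}$. Hence $\theta_\beta=\aleph_\beta$ for limit $\beta$. Write $F(\beta)=\beta'+k$ with $\beta'$ limit. No ordinal in $(\beta',\beta'+k]$ is available, so $(\theta_{\beta'+i},\theta_{\beta'+i+1},\emptyset)$ is a slot for $0<i<k$. Hence $\theta_{F(\beta)}=\aleph_{F(\beta)}$.

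Finally, let $\chi\in I\cap\theta_\omega$, and take $p\in G$ as long as in the proof of Lemma \ref{cof}. There are no low levels. So only finitely many intervals end at or below $\chi$, and they are all final. Below $p$ the forcing is therefore a product $\mathbb C\times\PP'$. Here $\mathbb C$ is a finite product of L\'evy collapses contained in $V_\chi$, and the direct extension order of $\PP'$ is $\chi$-closed. The factor $\PP'$ inherits the Prikry property, so it adds no bounded subsets of $\chi$. Thus $\chi$ is inaccessible after forcing with $\PP'$, and $2^{<\chi}=\chi$ in $V[G]$.
\end{proof}

\section{scale analysis}\label{scaleanalysis}

Call $(\rho,s)$ a \emph{point} if $\rho\in I\setminus K$ and there is a slot $(\sigma,\rho,s)$. This slot is unique. Let $\chi(\rho,s)$ be the right end of its final interval, which is a regular cardinal of $V[G]$. We have $\chi(\rho,\emptyset)=\rho$, and $\kappa_n^-<\chi(\rho,s)\leq\kappa_n$ when $n=\max(s)$. For a set of levels $y=\{n_1<\dots<n_k\}$, write $\pi_y=\pi_{n_k}\circ\dots\circ\pi_{n_1}$.

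\begin{lemma}\label{scale}
Let $(\rho,s)$ be a point. Let $Y$ be a set of nonempty finite sets $y$ of levels, each lying above $s$, such that $(\rho,s\cup y)$ is a point. Suppose that each set $Y_\ell=\{y\in Y:\min(y)\geq\ell\}$ is nonempty, and let $\mathcal F$ be the filter they generate. Then in $V[G]$, the product $\prod_{y\in Y}\chi(\rho,s\cup y)/\mathcal F$ has a scale of length $\chi(\rho,s)$.
\end{lemma}

\begin{proof}
Note that $Y\in V$, since there are no new reals. We work below a condition in $G$ whose length exceeds every level in $s$. It decides $\chi=\chi(\rho,s)$, and $\chi$ is not $\kappa_n$ for any remaining level $n$. If $p$ has length $\ell$ and $y\in Y_\ell$, then $p+\vec\pi$ forces $\chi(\rho,s\cup y)=\pi_y(\chi)$ for all sufficiently long $\vec\pi\in T^p$.

Let $\gamma<\chi$. Say that $p$ \emph{certifies} a name $\dot h$ for $\gamma$ if for each $y\in Y_\ell$ and all sufficiently long $\vec\pi\in T^p$, the ordinal $\pi_y(\gamma)$ is defined and $p+\vec\pi\Vdash\dot h(y)=\pi_y(\gamma)$. Every extension of $p$ then certifies $\dot h$ for $\gamma$.

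Each $p$ has a direct extension which certifies some name for $\gamma$. Indeed, for $y=\{n_1<\dots<n_k\}$ in $Y_\ell$, apply Lemma \ref{record} at level $n_i$ to the short function $\pi_{y\cap n_i}(\gamma)$, obtaining a tag $\epsilon_i$. Let $\dot h(y)$ name
\[
f_{n_k}(\epsilon_k,\dots f_{n_2}(\epsilon_2,f_{n_1}(\epsilon_1,\gamma))\dots).
\]
By $\sigma$-closure, one direct extension works for all $y$.

In $V[G]$, choose for each $\gamma<\chi$ a name certified for $\gamma$ by a member of $G$, and let $h_\gamma$ be its value. Given $\gamma<\gamma'$, one condition in $G$ certifies both names. If its length is $\ell$, then
\[
h_\gamma(y)<h_{\gamma'}(y)<\chi(\rho,s\cup y)\quad\text{for all }y\in Y_\ell.
\]
So the sequence is increasing modulo $\mathcal F$. For the same reason, any two choices of $h_\gamma$ agree modulo $\mathcal F$.

To see that it is cofinal, let $\dot h$ name a member of the product, and let $p$ have length $\ell$. By Theorem \ref{strongprikry} we may assume that for each $y\in Y_\ell$, the value $\dot h(y)$ is given along $T^p$ by a short function $\phi_y$. Then $\phi_y<\pi_y(\chi)$ a.e.

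We claim that for any short $\phi$ with $\phi<\pi_y(\chi)$ a.e., there is $\gamma<\chi$ with $\phi<\pi_y(\gamma)$ a.e. We prove this for the initial segments of $y$, by induction on their size. For the empty set it is Lemma \ref{short}(\ref{S1}). For the induction step, let $n=\max(y)$ and $y'=y\cap n$. Fix the coordinates up to and including $n$. Almost always, $\pi_y(\chi)$ is a regular cardinal in $(\kappa_n^-,\kappa_n]$, so it is not $\kappa_m$ for any $m>n$. By Lemma \ref{short}(\ref{S1}), the remaining section of $\phi$ has a least strict a.e.\ bound $\psi<\pi_y(\chi)$. Now fix only the coordinates below $n$. By \ref{O2} there is a unique $\phi'<\pi_{y'}(\chi)$ with $\psi=\pi_n(\phi')$ for almost all $\pi_n$. The function $\phi'$ is short, because it is determined by the corresponding sections of $\phi$ and $\pi_y(\chi)$. Apply the induction hypothesis to $\phi'$ and $y'$. This proves the claim.

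Since $Y$ is countable, one $\gamma<\chi$ works for all the $\phi_y$. Shrink the tree accordingly, and pass to a direct extension which certifies a name for $\gamma$. This condition forces $\dot h<\dot h_\gamma$ modulo $\mathcal F$.
\end{proof}

The next lemma shows that there are no unintended scales.

\begin{lemma}\label{cover}
Let $\beta\leq\delta$ be limit, and put $\Lambda=\theta_{F(\beta)}$. In $V[G]$ there are $\rho<\theta_\beta$ and a family of at most $\Lambda$ sets, each of size at most $\rho$, such that every countable subset of $\theta_\beta$ is contained in one of them.
\end{lemma}

\begin{proof}
Take $\alpha_0$ from \ref{F3}, and let $\rho=\theta_{\alpha_0}$ and $N=\{n:\Lambda_n\leq\Lambda\}$. Every sufficiently large level $n$ satisfies
\begin{equation}\label{three}
\kappa_n\leq\rho,\quad\text{or}\quad n\in N,\quad\text{or}\quad\kappa_n>\Lambda .
\end{equation}
Indeed, suppose $n$ is large and $\rho<\kappa_n\leq\Lambda$. Then $\alpha_0<b(n)<F(\beta)$ by \ref{N2}. So $F(b(n))\leq F(\beta)$, by \ref{F3} if $b(n)<\beta$, and by \ref{F2} if $b(n)>\beta$.

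A \emph{code} is an element of $V$ which consists of a finite $s\subseteq N$, tags $\epsilon_n<\Lambda_n$ and functions $e_n:\prod_{m\in s\cap n}\kappa_m\to\lambda_n$ for $n\in s$, and a function $\Psi:\prod_{n\in s}\kappa_n\to[\theta_\beta]^{\leq\rho}$. Its \emph{value} in $V[G]$ is $\Psi(\vec\nu)$, where
\[
\nu_n=f_n(\epsilon_n,e_n(\vec\nu\restriction n)).
\]
The value is empty if this recursion breaks down. Since $\Lambda^{<\Lambda}=\Lambda$ in $V$, there are at most $\Lambda$ countable sets of codes in $V$. For each of them, put the union of its values into the family.

By the $\sigma$-closure of $\leq^*$, it now suffices to prove the following. Suppose $\dot\xi$ names an ordinal below $\theta_\beta$, and (\ref{three}) holds from the length of $p$ on. Then there are a code and $q\leq^*p$ such that $q$ forces $\dot\xi$ into the value of the code.

Take $q$ and $\phi$ from Theorem \ref{strongprikry}, with $\ran(\phi)\subseteq\theta_\beta$. By (\ref{three}) and parts (\ref{S2}) and (\ref{S3}) of Lemma \ref{short}, there are a finite $s\subseteq N$ and a short $\Phi:\Omega_s\to[\theta_\beta]^{\leq\rho}$ with $\phi\in\Phi$ a.e. Apply Lemma \ref{short}(\ref{S4}) to $\Phi$, obtaining $\Psi$ and the $e_n$. In the notation of that lemma, each $e_n(\vec\nu\restriction n)$ is a short function of the coordinates below $n$. Apply Lemma \ref{record} to these functions in turn, obtaining the tags $\epsilon_n$. After shrinking the tree, $q+\vec\pi$ forces, for every sufficiently long $\vec\pi\in T^q$, that the code has value $\Phi(\vec\pi)$ and that $\dot\xi=\phi(\vec\pi)\in\Phi(\vec\pi)$. These conditions are predense below $q$.
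\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{strongprikry} and Lemma \ref{cardinals}, it remains to show that $\pp(\theta_\beta)=\Lambda$ in $V[G]$, where $\beta\leq\delta$ is limit and $\Lambda=\theta_{F(\beta)}$.

Take $\rho$ and the family from Lemma \ref{cover}. Let $a$ be the countable set of regular cardinals in $(\rho,\theta_\beta)$. The functions $\chi\mapsto\sup(X\cap\chi)$, for $X$ in the family, are cofinal in $\prod a$. So $\pp(\theta_\beta)\leq\Lambda$.

Conversely, let $\sigma\in I\setminus K$ with $\theta_\beta<\sigma\leq\Lambda$. For all sufficiently large $n$ in the block $b^{-1}\{\beta\}$ we have $\sigma\in P_n$, so $(\sigma,\{n\})$ is a point. The regular cardinals $\chi(\sigma,\{n\})$ increase to $\theta_\beta$. By Lemma \ref{scale}, their product has a scale of length $\sigma$ modulo finite. Hence $\pp(\theta_\beta)\geq\sigma$. If $\Lambda\in I$, take $\sigma=\Lambda$. Otherwise $\Lambda=\theta_{\beta'}^+$ for a limit $\beta'\geq\beta$, and we get $\pp(\theta_\beta)\geq\theta_{\beta'}$. The proof of Lemma \ref{laws} shows that $\pp(\theta_\beta)$ is regular, so again $\pp(\theta_\beta)\geq\Lambda$.
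\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Force as above, with $\delta=\omega\cdot(\eta+1)$ and $F$ constantly $\delta+2$. Then every $\lambda_n$ equals $\Lambda=\theta_{\delta+2}$. In $V[G]$ we have $\pp(\aleph_\omega)=\Lambda$. So every uncountable regular cardinal up to $\Lambda$ belongs to $\pcf\{\aleph_n:0<n<\omega\}$.

Fix a topology on $\eta+1$ as in the statement. It is zero-dimensional, being countable, compact and Hausdorff. Each nonempty closed set has a largest element, by compactness and the openness of initial segments. We define clopen sets $W_x$ with $\max(W_x)=x$, starting from $W_\eta=\eta+1$. Given $W_x$, partition the countable open set $W_x\setminus\{x\}$ into nonempty clopen subsets of the space. Call their maxima the \emph{children} of $x$, and for each child $x'$ let $W_{x'}$ be its piece. The maxima of the successive pieces that contain a given element strictly decrease. So every element is reached after finitely many steps.

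Let $s_\eta=\emptyset$. For a child $x'$ of $x$, choose a level $n(x')$ above $s_x$ such that $b(n(x'))=\omega\cdot(x'+1)$ and $\xi_{n(x')}>\omega\cdot x'$. Put $s_{x'}=s_x\cup\{n(x')\}$. The map $x\mapsto\kappa_{n(x)}$ is increasing, so by the definition of the sets $J_n$, each $(\Lambda,s_x)$ is a point. Let $\chi_x=\chi(\Lambda,s_x)$. These regular cardinals increase with $x$.

Let $D$ be an ultrafilter on $\eta+1$, and let $x$ be its limit. We show that $\cf(\prod_z\chi_z/D)=\chi_x$. This is trivial if $D$ is principal. Otherwise $D$ contains $W_x\setminus\{x\}$, and it contains $W_{x'}$ for no child $x'$ of $x$. For $z\in W_{x'}$ we have $\min(s_z\setminus s_x)=n(x')$, and the map $x'\mapsto n(x')$ is one-to-one. So $D$ extends the filter of Lemma \ref{scale} for the point $(\Lambda,s_x)$ and the sets $s_z\setminus s_x$, where $z\in W_x\setminus\{x\}$. That lemma gives the required cofinality.

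The closure of a set $Y$ consists of the limits of the ultrafilters that contain $Y$. The theorem follows.
\end{proof}

\begin{rmk}
The countability of $\delta$ is used to list the levels in type $\omega$, so that each level depends on only finitely many others. New ideas are needed to prescribe $\pp$ on all of $\aleph_{\omega_1}$ at once. There the behaviour of $F$ on stationary sets comes into play; see \cite{GSS}.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AM} U.~Abraham and M.~Magidor, ``Cardinal arithmetic,'' in \emph{Handbook of Set Theory}, pp.~1149--1227, Springer, 2010.

\bibitem{Easton} W.~B. Easton, ``Powers of regular cardinals,'' \emph{Annals of Mathematical Logic}, vol.~1, 1970.

\bibitem{GitikICM} M.~Gitik, ``The power set function,'' in \emph{Proceedings of the International Congress of Mathematicians (Beijing, 2002)}, vol.~I. arXiv:math/0212405.

\bibitem{GitikShort} M.~Gitik, ``Short extenders forcings I,'' \emph{Journal of Mathematical Logic}, vol.~12, 2012.

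\bibitem{Gitikblow} M.~Gitik, ``Blowing up the power of a singular cardinal of uncountable cofinality,'' \emph{Journal of Symbolic Logic}, vol.~84, pp.~1722--1743, 2019.

\bibitem{Gitikcol} M.~Gitik, ``Collapsing generators,'' preprint, 2019.

\bibitem{GitikSWH} M.~Gitik, ``Extender-based forcings with overlapping extenders and negations of the Shelah Weak Hypothesis,'' \emph{Journal of Mathematical Logic}, vol.~20, 2050013, 2020.

\bibitem{SCHrevisited} M.~Gitik and M.~Magidor, ``The singular cardinal hypothesis revisited,'' in \emph{Set Theory of the Continuum}, pp.~243--279, Springer, 1992.

\bibitem{EBF} M.~Gitik and M.~Magidor, ``Extender based forcings,'' \emph{Journal of Symbolic Logic}, vol.~59, 1994.

\bibitem{GSS} M.~Gitik, R.~Schindler and S.~Shelah, ``Pcf theory and Woodin cardinals,'' arXiv:math/0211433.

\bibitem{GitikShelah} M.~Gitik and S.~Shelah, ``On certain indestructibility of strong cardinals and a question of Hajnal and Shelah,'' \emph{Archive for Mathematical Logic}, vol.~28, 1989.

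\bibitem{Jir} S.~Jirattikansakul, ``Blowing up the power of a singular cardinal of uncountable cofinality with collapses,'' arXiv:2011.00409.

\bibitem{Magidor} M.~Magidor, ``On the singular cardinals problem I,'' \emph{Israel Journal of Mathematics}, vol.~28, pp.~1--31, 1977.

\bibitem{MerimovichGap} C.~Merimovich, ``A power function with a fixed finite gap everywhere,'' \emph{Journal of Symbolic Logic}, vol.~72, 2007.

\bibitem{Merimovichpri} C.~Merimovich, ``Prikry on extenders, revisited,'' \emph{Israel Journal of Mathematics}, vol.~160, 2007.

\bibitem{Shelah83} S.~Shelah, ``The singular cardinals problem: independence results,'' in \emph{Surveys in Set Theory}, London Mathematical Society Lecture Note Series 87, 1983.

\bibitem{ShelahBook} S.~Shelah, \emph{Cardinal Arithmetic}, Oxford Logic Guides 29, Oxford University Press, 1994.

\bibitem{Shelah666} S.~Shelah, ``On what I do not understand (and have something to say): Part I,'' \emph{Fundamenta Mathematicae}, vol.~166, 2000. arXiv:math/9906113.

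\bibitem{Solovay} R.~M. Solovay, ``Strongly compact cardinals and the GCH,'' in \emph{Proceedings of the Tarski Symposium}, American Mathematical Society, 1974.

\end{thebibliography}

\end{document}
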